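\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\mcf}{\mathscr F}
\newcommand{\mcg}{\mathscr G}
\newcommand{\mcm}{\mathscr M}
\newcommand{\mco}{\mathscr O}
\newcommand{\mcq}{\mathscr Q}
\newcommand{\mcr}{\mathscr R}
\newcommand{\mcu}{\mathscr U}

\begin{document}
\title[Large motions and the stored energy]{Large motions in elastodynamics and the inverse problem for the stored energy}
\author{Claude}
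\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonlinear elastodynamics for a heterogeneous, anisotropic and possibly prestressed body whose fastest wave is simple and compressional. We analyze the interaction of such waves on top of a motion of finite amplitude. Under an explicit generic condition on the acoustoelastic coefficients, we prove that the displacement-to-traction map determines the density, the interior motion, and the stored energy itself at every strain that an observable motion produces. No analyticity, smallness, convexity or non-trapping condition is needed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The stored energy in elastodynamics}
A hyperelastic material is described by its density and by one function, the stored energy. The familiar elastic constants are Taylor coefficients of this function at a single state. Our subject is the function itself, so we begin with the equations at finite strain.

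Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. At time $t$ the particle $x\in\overline\Omega$ is at $y(t,x)$, and $F=\nabla y$ is the deformation gradient. We call $(x,F)$ a {\em state}. The allowed states form a relatively open set $\mcu\subset\overline\Omega\times GL^+(3)$, which contains $\overline\Omega\times\{I\}$ and is invariant under $F\mapsto RF$, $R\in SO(3)$. A {\em body} consists of a positive density $\rho\in C^\infty(\overline\Omega)$ and a stored energy $W\in C^\infty(\mcu)$. We write $D$ for derivatives in $F$ and $S=DW$ for the Piola stress, and we require
\[
W(x,RF)=W(x,F),\qquad W(x,I)=0,\qquad \nabla\cdot S(x,I)=0.
\]
These conditions express frame indifference, a normalization, and the equilibrium of the reference configuration. The residual stress $S(x,I)$ need not vanish, and no material symmetry is assumed.

For an isotropic body without residual stress, the expansion in $e=\frac12(F^TF-I)$ reads
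\begin{equation}\label{five}
W=\frac\lambda2(\tr e)^2+\mu\tr e^2+\frac A3\tr e^3+B\tr e\,\tr e^2+\frac C3(\tr e)^3+O(|e|^4).
\end{equation}
This is the five constant model. Even the complete Taylor series at $e=0$ does not determine a smooth $W$ at any nonzero strain.

\subsection{The interaction of waves on a moving background}
The body starts from rest and is driven from the boundary:
\begin{equation}\label{ibvp}
\begin{gathered}
\rho\,\p_t^2y-\nabla\cdot S(x,\nabla y)=0\ \text{ in }[0,T]\times\Omega,\\
y=x+f\ \text{ on }[0,T]\times\p\Omega,\qquad y=x\ \text{ near }t=0.
\end{gathered}
\end{equation}
Boundary displacements $f$ are smooth and vanish near $t=0$, and we give them the $C^\infty$ topology. We call $f$ {\em admissible} if \eqref{ibvp} has a solution, smooth up to the boundary, with states in $\mcu$. The solution is called a {\em motion}. It need not be small.

Small waves on top of a motion are governed by the {\em acoustic tensor}, the symmetric matrix defined by
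\[
\Gamma(x,F,\xi)v\cdot v=\rho^{-1}D^2W(x,F)[v\otimes\xi,v\otimes\xi].
\]
We use the following conditions, for all states in $\mcu$ and all $\xi\ne0$.
\begin{itemize}
\item[(H1)] $\Gamma$ is positive definite and its largest eigenvalue $c(x,F,\xi)^2$ is simple.
\item[(H2)] The corresponding unit eigenvector $p(x,F,\xi)$ satisfies $p\cdot F^{-T}\xi\ne0$.
\end{itemize}
We call the fastest wave the P wave, and (H2) says that it changes volume. The other eigenvalues and eigenvectors belong to the {\em shear waves}. Their multiplicities may vary arbitrarily.

The P speed depends on the strain. At a given state, this acoustoelastic effect is described by the linear map $K$ which sends a matrix $G$ to the function $\xi\mapsto Dc(x,F,\xi)[G]$. Explicitly,
\begin{equation}\label{K}
2\rho\,c(\xi)\,KG(\xi)=D^3W[p\otimes\xi,p\otimes\xi,G].
\end{equation}
By frame indifference $KG$ depends only on the symmetric part of $F^TG$, so $K$ has rank at most six.

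\begin{definition}\label{defnd}
A state is {\em nondegenerate} if the following hold.
\begin{itemize}
\item[(N1)] $K$ has rank at least five.
\item[(N2)] There is $\eta\neq0$ such that for every shear eigenvector $s$ of $\Gamma(\eta)$, with eigenvalue $\omega^2$ and $\omega>0$, we have $K(s\otimes\eta)(\xi)\ne0$ for some $\xi$ with $\nabla_\xi c(\xi)\cdot\eta=\omega$.
\end{itemize}
\end{definition}

Condition (N2) says that every shear wave with wave vector $\eta$ changes the speed of some P wave that keeps pace with it. We check the following in Section \ref{sec-ex}. For any acoustic tensor satisfying (H1) and (H2), nondegeneracy holds for generic third order constants. For \eqref{five} at rest it holds when $\lambda+3\mu+A+2B\ne0$, which is the condition for the interaction P $+$ P $\to$ S in \cite{DUW}. For compressible neo-Hookean bodies it holds at all strains.

We perturb an admissible $f$ to $f+\eps_1f_1+\eps_2f_2+\eps_3f_3$, where the $f_k$ launch P waves, and test the $\eps_1\eps_2\eps_3$ term of the response against a fourth P wave. This detects whether the four rays meet. We never propagate a shear wave. The shear waves appear only as poles of the interaction coefficients, which is why their geometry plays no role.

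\subsection{The inverse problem}
For admissible $f$, the displacement-to-traction map is
\[
\Lambda_T(f)=S(x,\nabla y)\nu\,|_{[0,T]\times\p\Omega},
\]
where $\nu$ is the outer normal. Let $d(x)$ be the P wave travel time from $x$ to $\p\Omega$ in the body at rest. The {\em observable region} $\mco(f)$ is the set of points in $(0,T)\times\Omega$ from which a signal traveling at the P speed of the motion reaches $\p\Omega$ before time $T$; see Section \ref{sec-well}. Objects belonging to a second body carry a tilde.

\begin{theorem}\label{main}
Let $(\rho,W)$ and $(\wt\rho,\wt W)$ satisfy {\rm(H1)}. Assume that the first body satisfies {\rm(H2)} and that its nondegenerate states are dense in $\mcu$. Let $T>2\max d$. Suppose that $\Lambda_T=\wt\Lambda_T$ on an open set $\mcf\ni0$ of displacements admissible for both bodies. Then:
\begin{enumerate}
\item $\rho=\wt\rho$ in $\Omega$.
\item For every $f\in\mcf$, the two motions and their stresses agree in $\mco(f)$.
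\item $W=\wt W$ on the set of observable states
\[
\mcr=\{(x,R\nabla y(t,x)):\ f\in\mcf,\ (t,x)\in\mco(f),\ R\in SO(3)\}.
\]
This set is open and contains $\Omega\times SO(3)$.
\end{enumerate}
\end{theorem}

In particular the residual stress, the anisotropic stiffness tensor and the elastic constants of all orders are determined, with no gauge freedom. A restriction to attained states in (3) is unavoidable, since a motion is unaffected by changes of $W$ away from its states. We give two consequences, one for small data and one for large data.

\begin{cor}\label{corfive}
Let $W$ have the form \eqref{five}, with $\mu>0$, $\lambda+\mu>0$ and $\lambda+3\mu+A+2B\ne0$ on $\overline\Omega$. If $T>2\max d$, then $\Lambda_T$ on any neighborhood of $0$ determines $\rho,\lambda,\mu,A,B,C$. It also determines the remainder in \eqref{five} on a neighborhood of $\Omega\times\{e=0\}$.
\end{cor}

A {\em stable loading path} is a smooth family $Y_s$, $0\le s\le1$, of smooth deformations with states in $\mcu$, such that $Y_0=x$, $\nabla\cdot S(x,\nabla Y_s)=0$, and $\int D^2W(x,\nabla Y_s)[\nabla u,\nabla u]\,dx$ is coercive on $H_0^1(\Omega)$.

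\begin{cor}\label{corload}
For bodies as in Theorem \ref{main}, suppose that $\Lambda_T$ and $\wt\Lambda_T$ have the same domain and values for all $T$. Then $W=\wt W$ along every stable loading path of the first body. If $W$ is independent of $x$ and $\mcu=\overline\Omega\times V$ with $V$ connected, then $W=\wt W$ on all of $\mcu$.
\end{cor}

The closest earlier results concern the coefficients in \eqref{five}. De Hoop, Uhlmann and Wang \cite{DUW} recovered $\lambda,\mu,A,B$ when $\rho=1$, the boundary is strictly convex and there are no conjugate points. Uhlmann and Zhai \cite{UZ1,UZ2} added $C$ and $\rho$ under simplicity or a convex foliation condition. In \cite{UZ3} they treat non-trapping speeds with convex boundary, assuming $\lambda+3\mu+A+2B\neq0$. There they recover $\rho,\lambda,\mu,A,B$, and also $C$ on the closure of $\{\nabla(\mu^2/\rho)\ne0\}$. These papers work with a truncated stress and need only two derivatives of $\Lambda_T$ at zero. We use the exact frame indifferent equation and $\Lambda_T$ on an open set.

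For the linear isotropic problem see \cite{Ra}, \cite{HU} for residual stress, and the recent static uniqueness theorems \cite{OA,DD}. For smooth anisotropic media, the P wave geometry is studied in \cite{DILS}, its algebra in \cite{DILV}, and boundary determination in \cite{ISSW}. The recovery of a stored energy from interior displacements, within a given dictionary of energies, is considered in \cite{SeS}. General nonlinearities in semilinear wave equations are recovered in \cite{Ki,SS}.

Several ideas in the proof come from elsewhere. The use of wave interactions is due to Kurylev, Lassas and Uhlmann \cite{KLU}. Three nearly parallel incoming waves were used in \cite{CLOP}, and intersections of rays were detected by Gaussian beams in \cite{FLO}. Elastic beams without boundary reflections appear in \cite{UZ3}. Linearization at a nonzero solution goes back to Isakov \cite{Is}, and Sun and Uhlmann \cite{SU} dealt with a solution dependent diffeomorphism in an elliptic problem. Here the diffeomorphism acts on space-time and a priori preserves only the P cone. The main work is to show, using the shear poles and frame indifference, that it is the identity. We do not know whether nondegeneracy can be dropped.

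\section{The forward problem for large boundary data}\label{sec-well}
In this section we assume only (H1). Given a motion $y$, set
\[
Pu=\rho\,\p_t^2u-\nabla\cdot\big(D^2W(x,\nabla y)\nabla u\big).
\]
We use three standard consequences of the energy method for symmetric, strongly elliptic coefficients; see \cite{DH}, and \cite{Ch} for domains of dependence.
\begin{itemize}
\item[(W1)] The Dirichlet problem for $P$ with smooth data vanishing near $t=0$ has a unique smooth solution vanishing near $t=0$. Each $C^k$ norm of the solution up to time $t$ is bounded by a $C^{k'}$ norm of the data up to time $t$. The same holds backward in time.
\item[(W2)] The admissible displacements form an open set. The motion depends continuously on $f$, and smoothly on finitely many parameters in $f$.
\item[(W3)] If $f=0$ for $t\le\delta$, then $y=x$ for $t<\delta+d(x)$.
\end{itemize}
For (W2) one applies the iteration of \cite{DH} to the difference from the given motion, as is done at the rest state in \cite[Section 2]{DUW}. We extend the coefficients of $P$ to all $x\in\R^3$, keeping symmetry and strong ellipticity. The Cauchy problem on $\R^3$ is then well posed in all Sobolev spaces, and (H1) persists near $\overline\Omega$.

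Write $z=(t,x)$, $\zeta=(\tau,\xi)$ and $c(z,\xi)=c(x,\nabla y(z),\xi)$, and define $\Gamma(z,\xi)$ likewise. The function $c$ is even and analytic in $\xi\ne0$. Since $c^2=\max_{|v|=1}\Gamma v\cdot v$ is a maximum of uniformly convex quadratic forms, the slowness surface
\[
\Sigma=\Sigma_z=\{\xi:c(z,\xi)=1\}
\]
is an analytic sphere of positive curvature. We choose $p$ analytically on it. We identify $\xi\in\Sigma$ with the covector $(-1,\xi)$, and so regard $\Sigma$ as a surface in the projective space of covectors.

A {\em ray} is the projection to space-time of a null bicharacteristic of $\tau+c$. Unless stated otherwise, it is continued as long as it stays in $[0,T]\times\overline\Omega$. Its velocity is $\nabla_\xi c$. By the curvature of $\Sigma$, distinct rays are never tangent, and they meet at most once in a short time interval. A ray is {\em incoming} at an interior point $z$ if, followed backward from $z$, it first meets the boundary transversally and at a positive time. The restriction of its covector to $\R\times\p\Omega$ there is its {\em entry covector}. {\em Outgoing} rays and {\em exit covectors} are defined in the same way, with exit before time $T$.

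A Lipschitz curve $x(t)$ is {\em causal} if $\xi\cdot\dot x\le c(t,x,\xi)$ for all $\xi$. Let $t^+(z)$ be the earliest time at which a causal curve from $z$ reaches $\p\Omega$, with $t^+=T$ if there is none. Thus $\mco(f)=\{t^+<T\}$. Similarly $t^-(z)$ is the latest departure time of a causal curve from $\p\Omega$ to $z$. Curves which realize these times are called {\em optimal}.

\begin{lemma}\label{optimal}
If $z\in\mco(f)$, then an optimal curve from $z$ exists, and every such curve is an outgoing ray. No other ray through $z$ meets it after $z$. The set $\mco(f)$ is open, and on it $t^+$ is continuous and strictly increasing in $t$. The time reversed statements hold where $t^->0$.
\end{lemma}
\begin{proof}
Compactness of the set of causal curves gives existence and the lower semicontinuity of $t^+$. By the maximum principle for minimal time problems \cite{PBGM}, an optimal curve is a ray whose final $\xi$ is a positive multiple of $\nu$. It exits transversally, because $\xi\cdot\dot x=c>0$. Nearby rays therefore exit at nearby times, which gives upper semicontinuity.

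If another ray through $z$ met it later, the concatenated curve would be optimal. It would be a ray with the same exit point and the same final direction, so the two rays would coincide. Finally, a curve which waits at a point is causal but is not a ray, so it is not optimal. This gives the strict monotonicity.
\end{proof}

The next result shows that large strains are observable.

\begin{prop}\label{load}
Let $Y_s$ be a stable loading path. Then each state $(x,\nabla Y_s(x))$ is a limit of states attained by motions in their observable regions, with $T$ allowed to vary.
\end{prop}
\begin{proof}
It suffices to treat $s=1$. Reparametrize the path over $[0,2]$ so that it is constant near $0$ and on $[1,2]$. Solve
\[
\nabla\cdot(D^2W(x,\nabla Y_s)\nabla Z_s)=\rho\,\p_s^2Y_s,\qquad Z_s|_{\p\Omega}=0.
\]
Then $y_\delta=Y_{\delta t}+\delta^2Z_{\delta t}$ satisfies the equation on $[0,2/\delta]$ up to $O(\delta^4)$ in every $C^k$. Seek $y=y_\delta+r$ with $r|_{\p\Omega}=0$. For a large fixed $n$ put
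\[
E=\delta^8+\sum_{k\le n}\int\rho|\p_t^{k+1}r|^2+D^2W(x,\nabla y)[\nabla\p_t^kr,\nabla\p_t^kr]\,dx.
\]
While $r$ is small, coercivity and elliptic regularity give $\sum_{k\le n+1}\|\p_t^kr\|^2_{H^{n+1-k}}\lesssim E$. Time derivatives of $y_\delta$ are $O(\delta)$. The energy identities for the time differentiated equation therefore yield
\[
E'\lesssim(\delta+E^{1/2})E+\delta^4E^{1/2}.
\]
As long as $E^{1/2}\le\delta$ and $t\le2/\delta$, Gronwall's inequality gives $E^{1/2}\lesssim\delta^3$. So for small $\delta$ the local solution continues to $T=2/\delta$, and $\nabla y(1/\delta,\cdot)\to\nabla Y_1$. The speeds are bounded below, so the slice $t=1/\delta$ is observable.
\end{proof}

\section{Microlocal analysis of the linearized systems}\label{sec-lin}
From now on the hypotheses of Theorem \ref{main} are in force. Fix $f\in\mcf$, and let $P,\wt P$ be the linearizations at the two motions. They have the same Dirichlet-to-traction map. By Green's formula, their backward problems also have the same Dirichlet-to-traction map. We do not know yet that the coefficients agree at the boundary, and our first task is to show that P waves correspond to P waves nonetheless.

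We use Gaussian beams for the simple characteristic $\tau+c=0$; see \cite{Ral}. A {\em beam} is an asymptotic sum
\[
u=he^{i\varphi/h}(a_0+ha_1+\cdots),\qquad Pu=O(h^\infty),
\]
supported near a ray. On the ray, $\varphi=0$, $d\varphi$ is the covector of the bicharacteristic, and $a_0$ is a nonzero multiple of $p$. Moreover $\im\varphi$ is comparable to the squared distance to the ray. On a transversal hypersurface one may prescribe the Taylor series of $\varphi$, subject to these conditions, and those of the scalars $p\cdot a_k$, with $p$ frozen at the crossing point. If $d\varphi(z)=\kappa(-1,\xi)$ with $\xi\in\Sigma$, then
\begin{equation}\label{grad}
\nabla u(z)=\beta\,G(\xi)+O(h),\qquad G(\xi)=p(\xi)\otimes\xi,\quad\beta\ne0.
\end{equation}
For $\kappa<0$ we use complex conjugates of beams.

For a complex solution of $Pu=0$, the current
\begin{equation}\label{current}
\im\big(\rho\,\bar u\cdot\p_tu,\ -\bar u\cdot D^2W\nabla u\big)
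\end{equation}
is divergence free in space-time. Its flux through the boundary depends only on the Cauchy data. For a beam, its leading part near $z$ is
\begin{equation}\label{flux}
-h\kappa^{-1}\rho|\beta|^2e^{-2\im\varphi/h}\,(1,\nabla_\xi c(\xi)).
\end{equation}

\begin{lemma}\label{bdry}
Suppose that a beam of the first body crosses the boundary transversally at $z_0\in(0,T)\times\p\Omega$. Then there is a beam of the second body which crosses transversally at $z_0$ in the same sense, has the same phase on the boundary, and has the same Cauchy data near $z_0$ modulo $O(h^\infty)$.
\end{lemma}
\begin{proof}
Use coordinates $(z',x_3)=(t,x',x_3)$ with $\Omega=\{x_3>0\}$, and write $\zeta'=(\tau,\xi')$. Let $U$ consist of $u$ and $h/i$ times its conormal derivative. The equation $Pu=0$ becomes
\[
-ih\p_3U=M(z,-ih\p_{z'};h)U.
\]
The eigenvalues of the principal symbol $M_0$ are the six roots $\xi_3$ of $\det(\Gamma(\xi)-\tau^2)=0$.

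Let $Z$ be a group of roots which is separated from the others near some $(z,\zeta')$, where $\zeta'$ may be complex. The decoupling method of \cite{Tay} gives a unique formal symbol $\Pi_Z=\sum h^k\Pi_{Z,k}$ whose leading term is the spectral projection and which satisfies
\[
\Pi_Z^2=\Pi_Z,\qquad[-ih\p_3-M,\Pi_Z]=0.
\]
Products here are formal symbol products. At each order the first equation fixes the diagonal blocks, and the second is a Sylvester equation for the other blocks. The terms are therefore smooth in $z$ and holomorphic in $\zeta'$ as long as $Z$ stays separated. The projections are additive in $Z$, and those of disjoint groups annihilate each other.

{\em Step 1: complex frequencies.} Let $\xi'$ be real and $\im\tau\ne0$. No root is real, and three lie in the upper half plane. Let $\Pi$ be their projection. We claim that at $x_3=0$
\begin{equation}\label{range}
(1-\wt\Pi)\Pi=0.
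\end{equation}
For the equation with frozen coefficients on the half line, a decaying solution with zero Dirichlet value vanishes. This follows from Plancherel's theorem, since $\tau^2\notin[0,\infty)$. So the Dirichlet component is an isomorphism from the range of the leading term of $\Pi$ to $\mathbb C^3$. Given a compactly supported amplitude $\chi(z')$, we can then solve recursively for an approximate solution
\[
e^{i\zeta'\cdot z'/h}\sum_k h^ku_k(z',x_3/h)
\]
with boundary value $e^{i\zeta'\cdot z'/h}\chi$, in which the $u_k$ decay exponentially in the last variable. Its residual is $O(h^\infty)|e^{i\tau t/h}|$. By (W1) it approximates the exact solution with the same accuracy. Here we take the forward solution if $\im\tau<0$ and the backward solution if $\im\tau>0$. Hence the formal Cauchy data of these solutions are the same for both bodies.

These formal Cauchy data make up the range of $\Pi$. Indeed, the first nonzero term of $(1-\Pi)U$ would be a decaying solution of the frozen equation lying in the growing subspace, so $(1-\Pi)U=0$. Conversely, an element of the range of $\Pi$ is determined, order by order, by its Dirichlet component. This proves \eqref{range}.

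{\em Step 2: real frequencies.} Fix a boundary point and $\xi'\ne0$, and put $\tau_g=-\min_{\xi_3}c(\xi',\xi_3)$. For real $\tau<\tau_g$ all eigenvalues of $\Gamma$ are below $\tau^2$ at the minimizing $\xi_3$, and all tend to infinity with $|\xi_3|$. So all six roots are real. They are ordered as
\[
S^-<P^-<P^+<S^+,
\]
where $P^\pm$ are simple roots and $S^\pm$ are groups of two. The root $P^+$ belongs to the entering P ray and $P^-$ to the exiting one. For $v\neq0$ in the kernel of $\Gamma-\tau^2$ at a root, convexity of $\Gamma v\cdot v$ in $\xi_3$ shows that $\p_{\xi_3}\Gamma v\cdot v$ is positive at the plus roots and negative at the minus roots. Hence the plus roots move into the upper half plane for $\im\tau<0$, and the minus roots do so for $\im\tau>0$.

At $\tau=\tau_g$ the roots $P^\pm$ merge and stay away from $S^\pm$. The minimum defining $\tau_g$ is nondegenerate. So a small loop of $\tau$ around $\tau_g$ exchanges $P^+$ and $P^-$ and preserves $S^+$ and $S^-$.

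It follows that $\tau_g=\wt\tau_g$. Otherwise, continue the leading term of \eqref{range} around the smaller of the two numbers. One of two equal three dimensional subspaces would change and the other would not.

For $\tau<\tau_g$, identity \eqref{range} now gives $(1-\wt\Pi_Z)\Pi_Z=0$ for $Z=P^+\cup S^+$ and $Z=P^-\cup S^-$. By continuation around $\tau_g$ it also holds for $Z=P^-\cup S^+$ and $Z=P^+\cup S^-$. Multiply the two identities whose $Z$ contains $P^+$ on the right by $\Pi_{P^+}$. This shows that $\wt\Pi_{P^-}$, $\wt\Pi_{S^-}$ and $\wt\Pi_{S^+}$ all annihilate $\Pi_{P^+}$. Treating $P^-$ in the same way, we obtain
\begin{equation}\label{Prange}
\wt\Pi_{P^\pm}\Pi_{P^\pm}=\Pi_{P^\pm}.
\end{equation}
This extends to $\xi'=0$ by continuity.

{\em Step 3: beams.} Consider an entering beam; the other case is the same. Formal symbols act on the Taylor series of its amplitudes at $z_0$. We have $\Pi_{P^+}U=U$, because $\p_3\varphi-M_0$ is invertible on the complementary spectral subspace. By \eqref{Prange}, $\wt\Pi_{P^+}U=U$ on the boundary. Choose an entering beam $\wt u$ of the second body with the same boundary phase and with $\wt p\cdot\wt u=\wt p\cdot u$ on the boundary. There $U-\wt U$ lies in the range of $\wt\Pi_{P^+}$, whose leading term has rank one, and its Dirichlet component along $\wt p$ vanishes. So it vanishes to all orders. As $\im\varphi$ is comparable to $|z'-z_0'|^2$ on the boundary, the difference is $O(h^\infty)$.
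\end{proof}

For an incoming ray $\gamma$, we can now let $\wt\gamma$ be the ray of the second body with the same entry covector. For outgoing rays we use the exit covector. An incoming ray is {\em clean} if its first return to the boundary before time $T$, if there is one, is transversal. We cut off a beam along a clean ray outside $\overline\Omega$, just before entry and just after return.

\begin{prop}\label{beams}
Let $u$ be a beam along a clean incoming ray $\gamma$, and let $\wt u$ be the beam along $\wt\gamma$ given by Lemma \ref{bdry} at the entry point. Then $\wt\gamma$ is clean and has the same boundary points as $\gamma$ before time $T$. The solutions of the two linearized problems with Dirichlet data $u|_{\p\Omega}$ are $u+O(h^\infty)$ and $\wt u+O(h^\infty)$, locally uniformly for $t<T$. The time reversed statement holds for outgoing rays.
\end{prop}
\begin{proof}
The statement about the first body is (W1). For the second we must show that $u$ and $\wt u$ have the same Dirichlet data. Let $t_1$ be the first time at which $\gamma$ or $\wt\gamma$ returns to the boundary. We may assume $t_1<T$. If $\gamma$ returns at $t_1$, let $\wt u_e$ be the exiting beam given by Lemma \ref{bdry} at that point. Otherwise put $\wt u_e=0$.

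Let $v$ be the exact solution for the second body, extended by zero outside $\Omega$. Then $\wt Pv$ is a layer on the boundary determined by the Cauchy data of $v$, and these are the Cauchy data of $u$ modulo $O(h^\infty)$. Continue $\wt u$ in the extended medium up to time $t_1+\delta$ with $\delta$ small, and discard its part outside $\Omega$ near the entry point. Then $v$ and
\[
\wt u-1_{\R^3\setminus\Omega}\,\wt u_e
\]
solve the same Cauchy problem on $\R^3$, up to a source which is $O(h^\infty)$ in $L^1_tH^{-2}_x$. Hence $\wt u=\wt u_e+O(h^\infty)$ outside $\Omega$ for times near $t_1$. By interpolation this holds in every norm.

A beam whose ray touches the boundary is not negligible outside $\Omega$. So both rays return at time $t_1$, and the rays of $\wt u$ and $\wt u_e$ coincide afterwards. At time $t_1+\delta$ both beams are concentrated outside $\overline\Omega$, where they agree. Solving backward gives $\wt u=\wt u_e+O(h^\infty)$ in a full neighborhood of the exit point. Thus $u$ and $\wt u$ have the same Dirichlet data there too, and (W1) completes the proof.
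\end{proof}

Let $\Sym$ be the space of symmetric matrices, and let $q\odot\xi$ be the symmetric part of $q\otimes\xi$.

\begin{lemma}\label{control}
The matrices $F^Tp(\xi)\odot\xi$, with $\xi$ in any nonempty open subset of $\Sigma$, span $\Sym$. If there is an incoming ray at $z$, then there are $f_1,\dots,f_6$ such that, for the motions $y^\eps$ with data $f+\sum\eps_kf_k$, the map $\eps\mapsto(\nabla y^\eps)^T\nabla y^\eps(z)$ is a local diffeomorphism at $0$.
\end{lemma}
\begin{proof}
Suppose that $E\in\Sym$ is orthogonal to these matrices. By analyticity $p\cdot(FEF^T)F^{-T}\xi=0$ for all $\xi$. Taking $F^{-T}\xi$ to be an eigenvector of $FEF^T$ and using (H2), we get $E=0$. Now take six incoming rays whose matrices form a basis, and beams along them with $\beta=1$ at $z$. Let $f_k$ be the real parts of their boundary values near the entry points. By (W1) and \eqref{grad}, the differential is invertible for small $h$.
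\end{proof}

\section{The nonlinear interaction of P waves}\label{sec-non}

\subsection{Choice of the sources}
A {\em configuration} at $z$ is a quadruple $(\xi_0,\xi_1,\xi_2,\xi_3)$ of distinct coplanar points of $\Sigma_z$. The covectors $\zeta_k=(-1,\xi_k)$ satisfy a relation
\[
\kappa_0\zeta_0+\kappa_1\zeta_1+\kappa_2\zeta_2+\kappa_3\zeta_3=0.
\]
No three points of $\Sigma$ are collinear, so the relation is unique up to a factor and all $\kappa_k\ne0$. For $\{k,l,m\}=\{1,2,3\}$, the covector
\[
Q_{lm}=\kappa_l\zeta_l+\kappa_m\zeta_m
\]
represents the point where the lines $\xi_l\xi_m$ and $\xi_0\xi_k$ meet.

Consider all choices of a plane meeting the interior of $\Sigma$ together with four points on the section. They form a connected analytic manifold of dimension seven, in which the configurations are open and dense. Analytic continuation in the configuration will always take place on this manifold.

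Suppose that the rays $\gamma_1,\gamma_2,\gamma_3$ of a configuration are incoming at $z$ and that $\gamma_0$ is outgoing. We equip $\gamma_k$ with the bicharacteristic through $\kappa_k\zeta_k$, and $\wt\gamma_k$ with the corresponding one. The configuration is {\em regular} if:
\begin{itemize}
\item[(a)] the four rays are clean;
\item[(b)] no two of $\gamma_1,\gamma_2,\gamma_3$ have a common boundary point;
\item[(c)] wherever two of $\gamma_1,\gamma_2,\gamma_3$ meet, the sum of their covectors is not characteristic for $P$, and the same holds for $\wt\gamma_1,\wt\gamma_2,\wt\gamma_3$ and $\wt P$.
\end{itemize}

\begin{lemma}\label{regular}
Among points and configurations with three incoming rays and one outgoing ray, almost all are regular. For almost every $z$ and almost every pair of incoming rays at $z$, the pair satisfies {\rm(a)} and {\rm(b)}, and satisfies {\rm(c)} for all but finitely many ratios $\kappa_1:\kappa_2$.
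\end{lemma}
\begin{proof}
Rays form a five dimensional family, and those tangent to the boundary form a four dimensional one. This gives (a).

Fix $\gamma_1$. The choice of $z\in\gamma_1$ and of a second ray through $z$ depends on three parameters. The rays through an endpoint of $\gamma_1$ depend on two, and each meets $\gamma_1$ finitely often. This gives (b).

Now fix $z,\gamma_1,\gamma_2$. In each body the two rays meet finitely often. At each meeting their covectors span a plane which contains a nonzero covector with $\tau=0$, and such a covector is not characteristic. So (c) excludes only finitely many ratios $\kappa_1:\kappa_2$, that is, finitely many positions of $Q_{12}$. These correspond to a null set of pairs $(\xi_3,\xi_0)$. Fubini's theorem, applied to each pair of indices, finishes the proof.
\end{proof}

\subsection{Generation of the nonlinear response}
Take a regular configuration. Let $u_k$ be beams along $\gamma_k$, with phases $\varphi_k$, constants $\beta_k$ as in \eqref{grad}, and boundary values $f_k$. By Proposition \ref{beams} we may regard $u_1,u_2,u_3$ as exact forward solutions and $u_0$ as an exact backward solution. Let $y^\eps$ be the motion with data $f+\sum_{k=1}^3\eps_kf_k$. Derivatives in $\eps$ are taken at $0$ and are extended to complex data by multilinearity.

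The second derivative $w_{lm}=\p_{\eps_l}\p_{\eps_m}y^\eps$, $l\neq m$, has zero initial and Dirichlet data and solves
\[
Pw_{lm}=\nabla\cdot D^3W[\nabla u_l,\nabla u_m,\,\cdot\,].
\]
The right side is negligible away from the finitely many interior points of $\gamma_l\cap\gamma_m$. Near each of them $\im(\varphi_l+\varphi_m)$ is comparable to the squared distance to the point. By (c), the principal symbol of $P$ is invertible there at $d(\varphi_l+\varphi_m)$. We can therefore solve to all orders in $h$ by inverting the symbol, and then cut off. By (W1), $w_{lm}$ is the sum of these local solutions modulo $O(h^\infty)$.

Put $G_k=G(\xi_k)$ and $B_{lm}=D^3W[G_l,G_m,\,\cdot\,]$. For a noncharacteristic covector $\zeta=(\tau,\eta)$ and a matrix $X$ define
\[
N(\zeta)X=-\rho^{-1}\big((\Gamma(\eta)-\tau^2)^{-1}X\eta\big)\otimes\eta.
\]
This depends only on the projective class of $\zeta$. The leading term of the local solution gives
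\begin{equation}\label{second}
\nabla w_{lm}(z)=\beta_l\beta_m\,N(Q_{lm})B_{lm}+O(h).
\end{equation}
We define the {\em symbol} of the interaction by
\begin{equation}\label{symbol}
\mcm=D^4W[G_0,G_1,G_2,G_3]+\sum_{k=1}^3B_{0k}:N(Q_{lm})B_{lm},
\end{equation}
where $\{k,l,m\}=\{1,2,3\}$. Points inside $\Sigma$ are not characteristic, and each $Q_{lm}$ lies inside $\Sigma$ for some configurations. So $\mcm$ is a real meromorphic function of the configuration.

\begin{prop}\label{response}
For a regular configuration let
\[
I_h=\int_0^T\!\!\int_{\p\Omega}f_0\cdot\p_{\eps_1}\p_{\eps_2}\p_{\eps_3}\Lambda_T\Big(f+\sum\eps_kf_k\Big).
\]
If $z$ is the only common point of the four rays, then
\[
I_h=h^2\big(J\beta_0\beta_1\beta_2\beta_3\,\mcm+o(1)\big),\qquad
J=\int_{\R^4}e^{\frac i2\sum_k\varphi_k''(z)v\cdot v}\,dv\ne0.
\]
The same formula holds in the second body if the $\wt\gamma_k$ have exactly one common point and their covectors add up to zero there. If they have no common point, then $\wt I_h=O(h^\infty)$.
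\end{prop}
\begin{proof}
Differentiate \eqref{ibvp} three times, multiply by $u_0$ and integrate by parts. The third derivative of $y^\eps$ has zero initial and Dirichlet data, so it drops out. We obtain
\[
I_h=\int_0^T\!\!\int_\Omega D^4W[\nabla u_0,\nabla u_1,\nabla u_2,\nabla u_3]+\sum_{k=1}^3D^3W[\nabla u_0,\nabla u_k,\nabla w_{lm}].
\]
The integrand is negligible away from the common points of all four rays. At $z$ the phase $\sum\varphi_k$ vanishes to second order, and its Hessian has positive definite imaginary part. Rescale by $h^{1/2}$ around $z$ and use \eqref{grad} and \eqref{second}. By Proposition \ref{beams} and (c), the same computation applies to the second body.
\end{proof}

\subsection{Poles of the symbol}
We work at a fixed state. First note that (N2) is an open condition on $\eta$, on the state and on $W$. Indeed, the only critical values of $\nabla_\xi c\cdot\eta$ on $\Sigma$ are $\pm c(\eta)$. So for $0<\omega<c(\eta)$ the curve $\{\nabla_\xi c\cdot\eta=\omega\}$ is regular and moves continuously. Also, limits of unit shear eigenvectors are unit shear eigenvectors. Openness follows by compactness. In particular, at a nondegenerate state (N2) holds on an open set of $\eta$ on which the multiplicities of $\Gamma(\eta)$ are constant.

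Let $Q$ be a covector representing a point outside $\Sigma$. For $\xi\in\Sigma$, the line through $Q$ and $\xi$ meets $\Sigma$ in a second point
\[
\xi^*=[(-1,\xi)+r(\xi)Q],
\]
with $\xi^*=\xi$ if the line is tangent. The function $r$ is analytic on $\Sigma$. At a tangency this follows by dividing the equation of $\Sigma$ by $r$ and using the curvature of $\Sigma$. The configurations with $Q_{12}=Q$ are those with $\xi_2=\xi_1^*$ and $\xi_0=\xi_3^*$. They are parametrized by a dense open set of $(\xi_1,\xi_3)\in\Sigma\times\Sigma$.

Let $\mcq$ be the set of points $Q$ outside $\Sigma$ such that $\mcm$ is unbounded near {\em every} configuration with $Q_{12}=Q$.

\begin{lemma}\label{poles}
Let $\eta$ satisfy {\rm(N2)}, and let the multiplicities of $\Gamma$ be constant near $\eta$. Let $\omega^2$ be a shear eigenvalue of $\Gamma(\eta)$ with eigenprojection $\pi$, and put $Q=(-\omega,\eta)$.
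\begin{enumerate}
\item The vectors $g(\xi)=\pi\big(D^3W[G(\xi),G(\xi^*),\,\cdot\,]\eta\big)$, $\xi\in\Sigma$, span the eigenspace.
\item $Q\in\mcq$. In particular $\mcm\neq0$ for almost every configuration.
\item Every point of $\mcq$ is a characteristic covector of a shear wave.
\end{enumerate}
\end{lemma}
\begin{proof}
The line from $Q$ is tangent at $\xi$ exactly when $\nabla_\xi c(\xi)\cdot\eta=\omega$. In that case \eqref{K} gives $s\cdot g(\xi)=2\rho K(s\otimes\eta)(\xi)$ for $s$ in the eigenspace. So (1) follows from (N2).

Next let $Q$ be any point outside $\Sigma$, and consider configurations with $Q_{12}=Q$. With $r_k=r(\xi_k)$, the other two points are
\[
Q_{13}=[r_3\zeta_1-r_1\zeta_3],\qquad Q_{23}=[r_3(\zeta_1+r_1Q)+r_1\zeta_3].
\]
The vectors in brackets are analytic on the connected manifold $\Sigma\times\Sigma$. Given two secants through $Q$, we can label the four points so that the chords $\xi_1\xi_3$ and $\xi_0\xi_2$ cross. Then $Q_{13}$ is inside $\Sigma$ and is not characteristic. Another labeling does the same for $Q_{23}$. By analyticity, both points are noncharacteristic on a dense open subset of $\Sigma\times\Sigma$. If $Q$ is also noncharacteristic, $\mcm$ is bounded near these configurations. This proves (3).

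Return to $Q=(-\omega,\eta)$. Near the same configurations, only the term with $Q_{12}$ in \eqref{symbol} can be singular. It has a pole along the shear surface, whose residue is a nonzero multiple of $g(\xi_1)\cdot g(\xi_3)$. This function is analytic on $\Sigma\times\Sigma$, and by (1) it does not vanish identically on the diagonal. So $\mcm$ is unbounded near a dense set of configurations with $Q_{12}=Q$, and hence near all of them.
\end{proof}

\subsection{The nondegeneracy conditions}\label{sec-ex}
We now justify the statements made after Definition \ref{defnd}. Like (N2), condition (N1) is open.

\subsubsection{Generic bodies}
Fix a state $(x,F_0)$ at which (H1) and (H2) hold. Add to $W$ a term $\frac16\mathcal D[e,e,e]$, where $e=\frac12(F^TF-F_0^TF_0)$ and $\mathcal D$ is a symmetric trilinear form on $\Sym$. The acoustic tensor at the state is unchanged. The right side of \eqref{K} changes by $\mathcal D[E_\xi,E_\xi,E]$, where $E_\xi=F_0^Tp\odot\xi$ and $E$ is the symmetric part of $F_0^TG$.

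By Lemma \ref{control} we can choose six $E_{\xi_i}$ forming a basis. The matrix $\mathcal D[E_{\xi_i},E_{\xi_i},E_{\xi_j}]$ can then be prescribed arbitrarily. For (N2), fix $\eta$ and a shear eigenspace with basis $s_j$. Choose as many points $\xi_i$ on the curve $\{\nabla_\xi c\cdot\eta=\omega\}$ as there are $s_j$, with the $E_{\xi_i}$ not parallel. The products $E_{\xi_i}^2\,(F_0^Ts_j\odot\eta)$ are linearly independent in the symmetric algebra, by unique factorization. So the matrix $K(s_j\otimes\eta)(\xi_i)$ can also be prescribed arbitrarily.

Thus the state is nondegenerate for all $\mathcal D$ outside the zero set of a nonzero polynomial. Localize the perturbation, and apply Baire's theorem to a countable dense set of states with $F_0\notin SO(3)$. We conclude that the hypothesis of Theorem \ref{main} holds for a residual set of the energies satisfying (H1) and (H2).

\subsubsection{The five constant model}
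At $F=I$ we have $p=\xi/|\xi|$. For symmetric $G$, the cubic part of \eqref{five} at $F=I+G$ is
\[
(\mu+\tfrac13A)\tr G^3+(\tfrac12\lambda+B)\tr G\,\tr G^2+\tfrac13C(\tr G)^3.
\]
Hence, for $|\xi|=1$ and any $G$,
\[
2\rho c\,KG(\xi)=2(\lambda+3\mu+A+2B)\,G\xi\cdot\xi+(\lambda+2B+2C)\tr G.
\]
Suppose that $\lambda+3\mu+A+2B\ne0$. Then the kernel of $K$ on $\Sym$ lies in $\R I$, which gives (N1). For $s\perp\eta$, the function $K(s\otimes\eta)$ is a nonzero multiple of $(s\cdot\xi)(\eta\cdot\xi)$. It does not vanish identically on a circle $\eta\cdot\xi=\mathrm{const}>0$, which gives (N2).

\subsubsection{Neo-Hookean bodies}
Let $W=\frac12\mu(x)(|F|^2-3)+H(x,\det F)$ with $\mu>0$, $H''>0$, $H(x,1)=0$ and $H'(x,1)=-\mu(x)$. Put $n=F^{-T}\xi$ and $b=H''(\det F)^2$. Then $\rho\Gamma=\mu|\xi|^2+b\,n\otimes n$, so (H1) and (H2) hold on all of $GL^+(3)$. For $G=XF$ we have
\[
2\rho c\,KG(\xi)=-2b\,Xn\cdot n+b_1|n|^2\tr X
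\]
with a scalar $b_1$, which gives (N1). For a shear wave, $X=s\otimes F^{-T}\eta$ has trace zero, so the right side is a product of two nonzero linear forms in $\xi$. The curve in (N2) is an ellipse in a plane which misses the origin, so the product does not vanish identically on it. Thus every state is nondegenerate.

\section{The inverse problem}\label{sec-inv}
We first prove a local rigidity statement, and then propagate it from the boundary.

\begin{prop}\label{local}
Let $f\in\mcf$. Let $\gamma_-$ be incoming and $\gamma_+$ outgoing at $z_*$. Assume that these rays meet only at $z_*$, and that $\wt\gamma_-$ and $\wt\gamma_+$ meet at most once. Then there is a diffeomorphism
\[
\Psi(t,x)=(\theta(t),\psi(x))
\]
from a neighborhood of $z_*$ into $(0,T)\times\Omega$ with the following properties.
\begin{enumerate}
\item If $z$ is near $z_*$ and $\gamma$ is a ray through $z$ near $\gamma_-$ or $\gamma_+$, then $\wt\gamma$ passes through $\Psi(z)$.
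\item Let $F=\nabla y(z)$, $\wh F=\nabla_x(\wt y\circ\Psi)(z)$ and $\wh\Gamma(\xi)=\theta'(t)^2\,\wt\Gamma(\Psi(z),(d\psi)^{-T}\xi)$. Then $O=\wh FF^{-1}$ is a multiple of an orthogonal matrix, and $\wh\Gamma(\xi)=O\,\Gamma(z,\xi)\,O^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The hypotheses persist when $f$, the point and the two directions are slightly changed. Indeed, perturbed rays can only meet near a meeting point of the original ones, and there they meet at most once. We let $(f,z)$ vary in such a neighborhood. By Lemma \ref{control}, the pairs for which $(x,\nabla y(z))$ is nondegenerate form a dense open subset.

\smallskip
{\em Step 1: construction of $\Psi$.} Consider configurations with $\gamma_0$ near $\gamma_+$ and $\gamma_1,\gamma_2,\gamma_3$ near $\gamma_-$. Any such $\gamma_0,\gamma_1,\gamma_2$ can be completed to a configuration, by taking $\xi_3$ near $\xi_1$ on the plane section. Suppose that the state is nondegenerate, the configuration is regular and $\mcm\neq0$. Since $I_h=\wt I_h$, Proposition \ref{response} shows that the four rays $\wt\gamma_k$ have a common point. By Lemmas \ref{regular} and \ref{poles} these cases are dense. Taking limits, the four rays have a common point in all cases.

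The rays $\wt\gamma_0$ and $\wt\gamma_1$ meet only once. So their intersection does not change when $\gamma_1$ is replaced by $\gamma_2$. It is also the only nearby intersection of $\wt\gamma_1$ and $\wt\gamma_2$, so it does not depend on $\gamma_0$ either. We call it $\Psi(z)$, and (1) holds. The rays are not tangent, so the implicit function theorem shows that $\Psi$ is smooth in $z$ and in parameters of $f$, and depends continuously on $f$.

On the characteristic set $\{\tau+c=0\}$, the form $\zeta\cdot dz$ is invariant under the Hamilton flow and annihilates the Hamilton field. It is therefore the pullback of the canonical form of the boundary under the map to the entry, or exit, covector. The same holds in the second body. So if $\wt\zeta$ is the covector of $\wt\gamma$ at $\Psi(z)$, then $\wt\zeta\cdot d\Psi=\zeta\cdot dz$, that is,
\begin{equation}\label{lift}
\zeta=(d\Psi)^T\wt\zeta.
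\end{equation}
These covectors $\zeta$ span $\R^4$, so $\Psi$ is a local diffeomorphism. In particular its values are interior points. By \eqref{lift}, $(d\Psi)^T$ maps an open piece of $\wt\Sigma_{\Psi(z)}$ into $\Sigma_z$. Both are compact connected analytic surfaces in projective space, so it maps one onto the other. We use it to identify them.

\smallskip
{\em Step 2: $\Psi$ does not mix time and space.} Fix $f$, and a point $z$ with nondegenerate state at which almost all the configurations of Step 1 are regular.

Let $u,\wt u$ be corresponding beams. The tangent space to the graph of $d\varphi$ is the flow-out, under the linearized Hamilton flow, of the corresponding space for the boundary phase. The two boundary phases agree. By \eqref{lift}, the cotangent lift of $\Psi$ commutes with the maps to boundary covectors. Hence $\wt\varphi\circ\Psi-\varphi$ vanishes to third order at $z$. In particular $\wt J=|\det d\Psi|\,J$.

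The flux of \eqref{current} through a small transversal at $z$ equals, modulo $O(h^\infty)$, its flux through the boundary at the entry or exit point. So it equals the flux for $\wt u$ through the image of the transversal. By \eqref{flux},
\begin{equation}\label{action}
\kappa^{-1}\rho|\beta|^2\,d\Psi\,(1,\nabla_\xi c)=|\det d\Psi|\,\wt\kappa^{-1}\wt\rho\,|\wt\beta|^2\,(1,\nabla_\xi\wt c).
\end{equation}
Together with \eqref{lift}, this shows that $|\wt\beta/\beta|=m(\xi)$ for a positive analytic function $m$ defined on all of $\Sigma$. Proposition \ref{response} now gives
\[
\mcm^2=|\det d\Psi|^2\prod_{k=0}^3m(\xi_k)^2\ \wt\mcm^{\,2}
\]
for almost all configurations in an open set. By analytic continuation this holds identically. Hence $\mcq=\wt\mcq$.

The involution $R(\tau,\xi)=(\tau,-\xi)$ preserves the convex cone $\{-\tau>c(\xi)\}$ and the function $|\mcm|$. So it preserves $\mcq$. The involution $\wt R=(d\Psi)^TR\,(d\Psi)^{-T}$ of the second body also preserves the cone and $\mcq$. We claim that $R=\wt R$. The argument is the usual one for point reflections in a Hilbert geometry. Each involution fixes a vector inside the cone, say $n$ and $\wt n$, and equals $-1$ on a hyperplane. Put $L=R\wt R$.

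Suppose that $n$ and $\wt n$ are not parallel. Their plane meets the boundary of the cone in two half lines, spanned by $e_+$ and $e_-$. Both involutions exchange them: $Re_+=re_-$ and $\wt Re_+=\wt re_-$ with $r,\wt r>0$ and $r\ne\wt r$. So $Le_\pm=(\wt r/r)^{\pm1}e_\pm$. On the intersection of the two hyperplanes, which is a complementary subspace contained in $\{\tau=0\}$, $L$ is the identity. Thus the $L$-orbit of any point with $\tau\ne0$ accumulates at $[e_+]$ or $[e_-]$, which lie on $\Sigma$. But by Lemma \ref{poles} the invariant set $\mcq$ is nonempty and lies in the shear surfaces. These are compact and disjoint from both $\Sigma$ and $\{\tau=0\}$, a contradiction.

So $n$ and $\wt n$ are parallel. Then $L\zeta=\zeta+\ell(\zeta)n$ for a linear form with $\ell(n)=0$. All integer powers of $L$ preserve the cone, which forces $\ell=0$. This proves the claim.

Thus $d\Psi$ is block diagonal. By density this holds for all $(f,z)$ under consideration, so $\Psi=(\theta(t),\psi(x))$ on a product neighborhood. By \eqref{lift}, $\theta'>0$ and
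\begin{equation}\label{speed}
c(x,\nabla y(z),\xi)=\theta'(t)\,\wt c\big(\psi(x),(\nabla\wt y)(\Psi(z)),(d\psi)^{-T}\xi\big)\quad\text{for all }\xi.
\end{equation}
Also $\wt\kappa/\kappa=1/\theta'$, so \eqref{action} shows that $m$ does not depend on $\xi$.

\smallskip
{\em Step 3: variation of \eqref{speed}.} Fix $f$, and a point $z$ with nondegenerate state for which the second assertion of Lemma \ref{regular} holds. Take such a pair of rays $\gamma_1,\gamma_2$ through $z$ near $\gamma_-$, and beams along them with $\kappa_1,\kappa_2>0$ satisfying (c). We apply \eqref{speed} to $f+\eps_1f_1+\eps_2f_2$, whose map we denote by $\Psi_\eps$.

We claim that $\p_{\eps_1}\Psi_\eps$, $\p_{\eps_2}\Psi_\eps$ and $\p_{\eps_1}\p_{\eps_2}\Psi_\eps$ are $O(h^\infty)$ near $z$, with all derivatives. The corresponding derivatives of the motions are $O(h^\infty)$ away from $\gamma_1\cup\gamma_2$ and $\wt\gamma_1\cup\wt\gamma_2$. The value $\Psi_\eps(z')$ can be computed by following two outgoing rays from $z'$ to the boundary and returning along the corresponding rays of the second body. So the claim holds near $z'$ if these four segments miss the rays of the beams.

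Take $z'=z+\delta e$ with $\delta>0$ small, and outgoing rays close to one through $z$ near $\gamma_+$, with velocity $v_+$. In either body, an intersection with the rays of the beams could only occur close to $z$ or $\Psi(z)$. There the two pictures correspond under $\Psi$. So there is no intersection if the half line $e+\R_{\ge0}(1,v_+)$ misses the tangent lines of $\gamma_1$ and $\gamma_2$. This is true for $e=(1,0)$, since the half line then lies strictly inside the cone of causal vectors. It is also true for $e=(0,e')$ with generic $e'$. The first choice controls $\psi_\eps$ near $x$, and the second controls $\theta_\eps$ near $t$. This proves the claim.

We may therefore differentiate \eqref{speed} as if $\Psi$ were independent of $\eps$. Write the second body in the variables $(t,x)$ by means of $\Psi$, and mark its objects with a hat. Its acoustic tensor is $\wh\Gamma$, and $\wh KG$ depends only on the symmetric part of $\wh F^TG$.

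The first derivative of \eqref{speed} at $z$ gives $\beta_1KG(\xi_1)=\wh\beta_1\wh K\wh G(\xi_1)$ as $h\to0$. Here $|\wh\beta_1/\beta_1|$ is a constant $m_0$. By (N1), $KG(\xi_1)\ne0$ for all but finitely many $\xi_1$, because $q\odot\xi$ determines $\xi$ up to two directions. The functions $KG$ and $\wh K\wh G$ are real, so $\wh\beta_1=\pm m_0\beta_1$. One sign occurs on a set of positive measure. After choosing the sign of $\wh p$, analytic continuation gives
\begin{equation}\label{first}
KG(\xi)=m_0\wh K\wh G(\xi)\quad\text{for all }\xi\in\Sigma.
\end{equation}
Consequently $\wh\beta_k=m_0\beta_k$ for almost all directions.

By \eqref{second}, the mixed derivative of \eqref{speed} then gives
\begin{equation}\label{mixed}
D^2c[G_1,G_2]+K\big(N(\zeta)B_{12}\big)=m_0^2\Big(D^2\wh c\,[\wh G_1,\wh G_2]+\wh K\big(\wh N(\zeta)\wh B_{12}\big)\Big),
\end{equation}
where $\zeta=\kappa_1\zeta_1+\kappa_2\zeta_2$. Both sides are rational in $\kappa_1:\kappa_2$, with coefficients analytic on $\Sigma\times\Sigma$. So \eqref{mixed} holds for all distinct $\xi_1,\xi_2\in\Sigma$, as an identity of rational functions on the line through them.

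Choose an open set $V$ of vectors $\eta$ on which (N2) holds and both $\Gamma$ and $\wh\Gamma$ have constant multiplicities. Let $Q=(-\omega,\eta)$ be a shear covector with $\eta\in V$, and take a secant of $\Sigma$ through $Q$. This line is transversal to every characteristic sheet of either body. Indeed, for $v\neq0$ the quadratic form $\Gamma v\cdot v-\tau^2|v|^2$ takes both signs on the line, so its zeros are simple, and the same holds for $\wh\Gamma$. Thus both sides of \eqref{mixed} have at most a simple pole at $Q$. Comparing residues gives
\[
K(g(\xi_1)\otimes\eta)=\wh K(\wh s\otimes\eta)\quad\text{for some }\wh s\in\ker(\wh\Gamma(\eta)-\omega^2).
\]
Secants are dense among the lines from $Q$ to $\Sigma$, so by Lemma \ref{poles} these vectors $g(\xi_1)$ span the eigenspace. Together with \eqref{first}, we have shown the following for all three waves. If $\eta\in V$ and $\Gamma(\eta)s=\omega^2s$, then there is $\wh s$ with
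\begin{equation}\label{modes}
\wh\Gamma(\eta)\wh s=\omega^2\wh s,\qquad K(s\otimes\eta)=\wh K(\wh s\otimes\eta).
\end{equation}

\smallskip
{\em Step 4: frame indifference.} Write
\[
K(s\otimes\eta)=k(F^Ts\odot\eta),\qquad\wh K(s\otimes\eta)=\wh k(\wh F^Ts\odot\eta),
\]
with $k,\wh k$ linear on $\Sym$. By (N1), $\dim\ker k\le1$. After shrinking $V$, the map $k$ is injective on $\R^3\odot\eta$ for $\eta\in V$. By \eqref{modes} and a dimension count, so is $\wh k$, and
\[
k(\R^3\odot\eta)=\wh k(\R^3\odot\eta)=:E_\eta.
\]
For independent $\eta,\eta'\in V$, the sum $\R^3\odot\eta+\R^3\odot\eta'$ is the hyperplane $\{X:Xn\cdot n=0\}$ with $n=\eta\times\eta'$. For a dense open set of pairs, $k$ is injective on this hyperplane. Then $E_\eta\cap E_{\eta'}$ is a line, and it contains both $k(\eta\odot\eta')$ and $\wh k(\eta\odot\eta')$. By continuity these two vectors are proportional for all $\eta,\eta'\in V$.

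For fixed $\eta$ we thus have two isomorphisms from $\R^3$ to $E_\eta$ which are proportional at each point of an open set. They differ by a constant factor, and by symmetry the factor does not depend on $\eta$. The products $\eta\odot\eta'$ span $\Sym$. Therefore $k=\sigma\wh k$ with a constant $\sigma\ne0$.

In \eqref{modes} we now have $\wh s=Ls$, where $L=\sigma\wh F^{-T}F^T$. So $\wh\Gamma(\eta)L=L\Gamma(\eta)$ for $\eta\in V$, and hence for all $\eta$. Both acoustic tensors are symmetric, so $L^TL$ commutes with every $\Gamma(\eta)$. Each $p(\eta)$ is then an eigenvector of $L^TL$, and by continuity the eigenvalue is constant. The vectors $p(\eta)$ span $\R^3$, since by (H2) $p(F^Tn)\cdot n\ne0$ for every $n\neq0$. So $L^TL$ is scalar, and $O=\sigma L^{-T}$ is a multiple of $L$. This proves (2) for a dense set of $(f,z)$, and by continuity for all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
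For $f\in\mcf$, let $\mcg$ be the set of interior points near which $y=\wt y$ and $\Gamma(z,\cdot)=\wt\Gamma(z,\cdot)$. We first show that $\mco(f)\subset\mcg$. We use Liouville's theorem, which says that a smooth conformal map of a domain in $\R^3$ is a M\"obius transformation.

\smallskip
{\em Near the boundary.} Let $I\subset(0,T)$ be a compact interval which contains a time before $f$ starts. Let $\Omega'$ be a thin collar of $\p\Omega$. Through each $z\in I\times\Omega'$ pass a unique short incoming ray $\gamma_-$ and a unique short outgoing ray $\gamma_+$ with $\xi'=0$ at the boundary. Between the entry and exit times, the distance to $\p\Omega$ increases along $\gamma_-,\wt\gamma_-$ and decreases along $\gamma_+,\wt\gamma_+$. So Proposition \ref{local} applies. The map $\Psi(z)=\wt\gamma_-\cap\wt\gamma_+$ is defined on all of $I\times\Omega'$, and it tends to the identity at the boundary. Its product form gives $\Psi(t,x)=(t,\psi(x))$.

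Fix $t$ and work near a boundary point. The map $\wt y(t,\cdot)\circ\psi\circ y(t,\cdot)^{-1}$ is conformal, so it is a M\"obius transformation. It fixes a piece of the surface $y(t,\p\Omega)$ pointwise and preserves its sides. Hence it is the identity, and $\wt y(t,\psi(x))=y(t,x)$. By Liouville's theorem this identity propagates through the collar. At a time before $f$ starts it says that $\psi(x)=x$. Then $y=\wt y$ and $O$ is the identity, so $I\times\Omega'\subset\mcg$.

\smallskip
{\em The body at rest.} For $f=0$ we have $\mcg=(0,T)\times\Omega_0$, where $\Omega_0$ contains a collar. Suppose that $\Omega_0\ne\Omega$. Let $x_*$ minimize $d$ on $\Omega\setminus\Omega_0$, and put $z_*=(T/2,x_*)$. Take a shortest path from $\p\Omega$ to $x_*$. Let $\gamma_-$ traverse it inward and let $\gamma_+$ traverse it outward. Since $T>2d(x_*)$, these are distinct optimal rays, incoming and outgoing at $z_*$.

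The speeds agree in $\{d<d(x_*)\}$, and to infinite order on its closure. So the two segments are also rays of the second body. They are optimal for it, because any path from $x_*$ to $\p\Omega$ needs time at least $d(x_*)$ after it last leaves $\{d\ge d(x_*)\}$. By Lemma \ref{optimal}, Proposition \ref{local} applies, and $\Psi(z_*)=z_*$.

Near a point of $\gamma_-$ shortly before $z_*$, the nearby incoming rays have stayed in $\mcg$. So $\Psi$ is the identity there. The same holds near the points of $\gamma_+$ shortly after $z_*$. Hence $\theta(t)=t$. The map $\psi$ is conformal and is the identity on an open set, so it is the identity. Thus $x_*\in\Omega_0$, a contradiction. We conclude that $\Gamma(x,I,\cdot)=\wt\Gamma(x,I,\cdot)$ in $\Omega$.

\smallskip
{\em A general motion.} Let $f=0$ for $t\le\delta$. By (W3) and the previous step, $\mcg$ contains $\{t<\delta+d(x)\}$. All other points have $t^-\ge\delta$. Suppose that $\mco(f)\not\subset\mcg$. For $T'<T$ the set $\{t^+\le T'\}\setminus\mcg$ is compact, by the first step. So $t^+$ attains its minimum $t_1$ on $\mco(f)\setminus\mcg$, say at $z_*=(t_*,x_*)$.

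The open set $E=\{t^+<t_1\}$ lies in $\mcg$, so $c$ and $\wt c$ agree to infinite order on $\overline E$. Let $\gamma_+$ be an optimal outgoing ray at $z_*$. By Lemma \ref{optimal}, $\overline E$ contains the causal past of its exit point. If $\gamma_+$ is not an optimal incoming ray at $z_*$, let $\gamma_-$ be one. If it is, let $\gamma_-$ be a different, nearby incoming ray. In both cases the two rays meet only at $z_*$, by Lemma \ref{optimal}.

We have $\wt\gamma_+=\gamma_+$, and $\wt\gamma_-=\gamma_-$ up to $z_*$. Moreover $\gamma_+$ is optimal for the second body. To see this, suppose that a causal curve of the second body from $z_*$ reached $\p\Omega$ before time $t_1$. After its last point outside $E$ it would be causal for the first body. That point would then lie in $E$, which is absurd. Hence $\wt\gamma_-$ and $\wt\gamma_+$ also meet only at $z_*$, and Proposition \ref{local} applies with $\Psi(z_*)=z_*$.

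Incoming rays at a point of $E$ have stayed in $E$, so $\Psi$ is the identity on $E$ near $z_*$. The set $E$ contains all points obtained from points of $\gamma_+$ by slightly decreasing $t$. It therefore meets every nearby time slice, and every nearby line $x=\mathrm{const}$, close to $z_*$. The product form of $\Psi$ shows that $\Psi$ is the identity near $z_*$. On each slice, $\wt y\circ y^{-1}$ is then conformal and is the identity on an open subset. So $y=\wt y$ near $z_*$, and $O$ is the identity. Thus $z_*\in\mcg$, a contradiction. This proves that $\mco(f)\subset\mcg$.

\smallskip
{\em The density.} A point of $\mco(0)$ stays observable under small changes of $f$. Differentiating $y=\wt y$ at $f=0$, we find that the linearized solutions with the same data agree near $t=T/2$. Conservation of \eqref{current} gives
\[
\im\int_\Omega(\rho-\wt\rho)\,\bar u\cdot\p_tu\,dx=0\quad\text{at }t=T/2.
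\]
Take a beam along an incoming ray at $(T/2,x)$ and let $h\to0$. By \eqref{flux}, $\rho(x)=\wt\rho(x)$.

\smallskip
{\em The stress and the energy.} By frame indifference, $W-\wt W=\phi(x,F^TF)$ with $\phi$ smooth. Let $(x,F)$ be the state at a point of $\mco(f)$, and put $X=F^TF$. Since $\rho\Gamma=\wt\rho\,\wt\Gamma$ there, the second derivative of $W-\wt W$ vanishes in every direction $F^{-T}q\otimes\xi$. This means
\[
(X^{-1}q\cdot q)(\phi'\xi\cdot\xi)+2\phi''[q\odot\xi,q\odot\xi]=0\quad\text{for all }q,\xi,
\]
where primes denote derivatives in $X$. The second term is symmetric in $q$ and $\xi$, so the first one is too. Hence $\phi'$ is a multiple of $X^{-1}$. In other words,
\[
(S-\wt S)(x,\nabla y)=\varpi(t,x)\operatorname{cof}\nabla y\quad\text{in }\mco(f)
\]
for a scalar function $\varpi$. Both bodies have the same density and the same motion, so the left side is divergence free. The Piola identity $\nabla\cdot\operatorname{cof}\nabla y=0$ gives $\nabla_x\varpi=0$.

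Each point of $\mco(f)$ is joined to $\p\Omega$ within its time slice of $\mco(f)$, by the spatial projection of an optimal ray. At the boundary the tractions agree, so $\varpi$ vanishes there. Hence $\varpi=0$, which completes the proof of (2).

It follows that $\p_t[(W-\wt W)(x,\nabla y)]=0$ in $\mco(f)$. This region is preserved when $t$ decreases, and both energies vanish at rest. So $W=\wt W$ on $\mcr$. The state $(x,I)$ is attained for $f=0$ at $(T/2,x)$, where there is an incoming ray. Observable points with any other state have $t^->0$, and so they too have an incoming ray. Hence $\mcr$ contains $\Omega\times SO(3)$, and it is open by Lemma \ref{control}.
\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary \ref{corfive}, shrink $\mcu$ to a neighborhood of $\overline\Omega\times SO(3)$. By Section \ref{sec-ex} and openness, (H1), (H2) and nondegeneracy then hold at all states. Apply Theorem \ref{main} with $\mcf$ a small neighborhood of $0$.

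The first assertion of Corollary \ref{corload} follows from Theorem \ref{main}, Proposition \ref{load} and continuity. If $W$ is independent of $x$, then $Y_s=F_sx$ is an equilibrium for every smooth path $F_s$ in $V$ starting at the identity. It is stable by (H1) and Plancherel's theorem. This gives the second assertion.
\end{proof}

\end{document}
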